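\documentclass[10pt]{amsart}

\usepackage{amsmath, amsfonts, amsthm, amssymb, fullpage, enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\def\N{\mathbb{N}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\norm#1{\|#1\|}
\def\md#1{\ (\mathrm{mod}\ #1)}

\begin{document}
\title{Polynomial Values with Prescribed and Missing Digits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11A63, 11P55}
\begin{abstract} We show that in every base a positive proportion of the digits of a polynomial value $h(m)$, in arbitrary positions, can be prescribed subject to a local condition, and we count the solutions asymptotically. If $h$ has degree $\ell$ and the base is $g$, one can instead exclude any $g/(9\ell^3)$ digits from every position. In particular, a digit can be omitted once $g\geq 9\ell^3$, where Maynard required $g>\exp(\exp(2\ell))$. Using the zero-free half-plane for Dirichlet $L$-functions, we obtain results of the same shape for $h(p)$ with $p$ prime.
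\end{abstract}
\maketitle

\setlength{\parskip}{7pt}
\section{Introduction}
The last third of the digits of a cube are easy to control. Cubing permutes the units modulo $10^k$, and the integers whose cubes have $n$ decimal digits fill an interval of length more than $10^{n/3}/2$. Hence, for $k\leq n/3-1$, every string of $k$ digits ending in $1$, $3$, $7$ or $9$ terminates some $n$-digit cube. There are fewer than $10^{n/3}$ such cubes, so the proportion $1/3$ cannot be increased. This argument says nothing if the positions are scattered through the expansion, or if we ask that some digit never occur. The following definition covers both requests.

\begin{definition} Let $g\geq 2$. A \textit{box} of length $n$ in base $g$ is a set
$$B=\{x_0+x_1g+\cdots+x_{n-1}g^{n-1} \ : \ x_j\in D_j\},$$
where each $D_j\subseteq\{0,\dots,g-1\}$ is nonempty. Position $j$ is \textit{prescribed} if $|D_j|=1$ and \textit{free} if $|D_j|=g$. A \textit{cylinder} is a box in which every position is prescribed or free.
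\end{definition}

The simplest new case of our results, which we treat separately in Section \ref{modelS}, concerns cubes in decimal cylinders.

\begin{theorem}\label{modelI} Suppose $B$ is a cylinder of length $n$ in base $10$ with at most $n/36$ prescribed positions. If the leading digit is prescribed and nonzero, and the last digit is prescribed and coprime to $10$, then
$$\#\{m\in\N : m^3\in B\}=\big(1+O(n^{-\eta})\big)\sum_{x\in B}\frac{1}{3x^{2/3}},$$
where $\eta>0$ and the implied constant are absolute.
\end{theorem}

\noindent \textit{Notational Remark.} Throughout, $h\in\Z[x]$ has degree $\ell\geq2$ and leading coefficient $a_\ell>0$, and
$$N=g^n,\qquad X=N^{1/\ell},\qquad \rho(x)=\ell^{-1}a_\ell^{-1/\ell}x^{1/\ell-1}.$$
Thus $\rho(x)$ is the density of the values of $h$ near $x$. We take $n$ large and $\epsilon>0$ arbitrarily small. Implied constants may depend on $g$, $h$, $\epsilon$, the residue class introduced below, and fixed exponents such as $c$. They never depend on $n$ or on the sets $D_j$.

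\subsection{Main Results}

\subsubsection{Integer inputs}
If $s_j=g-|D_j|$ digits are excluded from position $j$, we define the \textit{weight} of the box to be
$$w(B)=\sum_{j=0}^{n-1}\min\{1,4s_j/g\}.$$
The weight of a cylinder is its number of prescribed positions.

Some local hypothesis is needed. For instance, cubes ending in $3k$ zeros are about $10^{2k}$ times more common than $\rho$ suggests, because the derivative of $x^3$ vanishes at $0$. We therefore count inputs in residue classes that avoid the $p$-adic zeros of $h'$ for $p\mid g$. Here $v_p$ denotes the $p$-adic valuation.

\begin{definition} Let $G$ be a power of $g$. The class $b \md G$ is \textit{regular} if $v_p(h'(b))<v_p(G)$ for every prime $p\mid g$. In this case we put $H=G\cdot\gcd(h'(b),G)$.
\end{definition}

\noindent Every integer $b$ with $h'(b)\neq0$ lies in a regular class, and $h(m)\equiv h(b)\md H$ throughout that class. To describe the admissible weights, put
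$$\Phi_g(c)=c\Big(1+\log_g\big(2+c^{-1}\log g\big)\Big),\qquad \kappa_2=\frac18,\qquad \kappa_\ell=\frac{1}{\ell\min\{2^{\ell-1},\ell(\ell-1)\}}\quad(\ell\geq3).$$
Note that $\Phi_g(c)\to0$ as $c\to0$, and that $\ell^{-3}\leq\kappa_\ell\leq1/(4\ell)$.

\begin{theorem}\label{main1} Suppose $b\md G$ is regular and $c>0$ satisfies $\Phi_g(c)<\kappa_\ell$. There exists $\eta>0$ such that for every box $B$ of length $n$ with $0\notin D_{n-1}$ and $w(B)\leq cn$,
$$\#\{m\in\N : m\equiv b\md G,\ h(m)\in B\}=\big(1+O(n^{-\eta})\big)\frac HG\sum_{\substack{x\in B\\ x\equiv h(b)\md H}}\rho(x).$$
\end{theorem}

\noindent The congruence modulo $H$ involves only boundedly many final digits, and the theorem shows that it is the only obstruction. The two extreme kinds of box give the following, as we check in Section \ref{special}.

\begin{corollary}\label{cor} The formula of Theorem \ref{main1} holds for boxes with $0\notin D_{n-1}$ in each of the following cases.
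\begin{enumerate}[(i)]
\item The base is arbitrary, and all but at most $n/(10\ell^3\log\ell)$ positions are free.
\item We have $g\geq9\ell^3$, and at most $g/(9\ell^3)$ digits are excluded from each position, not counting the leading zero.
\end{enumerate}
\end{corollary}

\subsubsection{Prime inputs}
Restricting the input to the primes costs only an absolute constant in the exponent $\ell^{-3}$.

\begin{theorem}\label{main2} Suppose $b\md G$ is regular, $(b,g)=1$, and $c>0$ satisfies $\Phi_g(c)<1/(120\ell^3)$. There exists $\eta>0$ such that for every box $B$ of length $n$ with $0\notin D_{n-1}$ and $w(B)\leq cn$,
$$\sum_{\substack{p\equiv b\md G\\ h(p)\in B}}\log p=\big(1+O(n^{-\eta})\big)\frac H{\phi(G)}\sum_{\substack{x\in B\\ x\equiv h(b)\md H}}\rho(x).$$
\end{theorem}

\noindent \textit{Remark on the input to Theorem \ref{main2}.} The proof uses the zero-free half-plane for Dirichlet $L$-functions from the recent preprint \cite{QRH}, stated as Lemma \ref{qrh}. Theorems \ref{modelI} and \ref{main1} and Corollary \ref{cor} do not depend on it.

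\subsection{Motivation from the Digits of Primes} These questions have been studied most closely for the primes themselves. After work of several authors, including Harman and K\'atai \cite{HK}, a positive proportion of prescribed digits was reached by Bourgain in base $2$ and by Swaenepoel in general.

\begin{thmA}[\cite{Bour}, \cite{Sw1}] For each $g\geq2$ there exists $c>0$ with the following property. A cylinder of length $n$ with at most $cn$ prescribed positions, whose last digit is prescribed and coprime to $g$, contains asymptotically the expected number of primes.
\end{thmA}

\noindent Swaenepoel \cite{Sw2} has obtained an analog for squares. We know of no earlier result allowing a positive proportion of arbitrary positions for a polynomial of degree at least $3$, or for any nonlinear polynomial with prime inputs.

As for missing digits, Maynard \cite{May1} showed that infinitely many primes omit any given decimal digit. For polynomials he proved the following.

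\begin{thmB}[Theorem 1.2 in \cite{May2}] If $g>\exp(\exp(2\ell))$, then there is an asymptotic formula for the number of values of $h$ below $g^n$ that omit a given digit. In particular, there are infinitely many such values unless there is a $g$-adic obstruction.
\end{thmB}

\noindent He also notes that for large $g$ one can exclude any $g^{1/(\ell2^\ell)-\epsilon}$ digits. Corollary \ref{cor} lowers the base from doubly exponential to cubic in $\ell$, and raises the number of arbitrary excluded digits to a positive proportion of $g$. For cubes, Theorem B needs $g>10^{175}$, while Theorem \ref{main1} applies with $g=100$. Within its range, Theorem B has a smaller error term than ours and also counts the inputs near the zeros of $h'$.

\subsection{Sieving the Digits and Expected Bounds} As in \cite{Bour} and \cite{May2}, we play a uniform bound for an exponential sum against the $L^1$ norm of the Fourier transform of a set defined by digits. For a missing digit, the bound for this norm in \cite{May2} is about $(\log g)^n$. A sum over $X$ inputs cannot save more than $g^{n/\ell}$ uniformly, so a direct comparison needs $g$ to be exponential in $\ell$, even with optimal Weyl estimates.

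We make the comparison only for cylinders. We then regard an excluded digit in position $j$ as an event to be sieved out, and pass to a general box by Brun's pure sieve. Truncated inclusion-exclusion was used in this way by Even, Goldreich, Luby, Nisan and Veli\v{c}kovi\'c \cite{EGLNV}, to show that product sets cannot distinguish limited independence from full independence. The difficulty here is that the sieve has exponentially many terms, whereas Theorem \ref{modelI} saves only a power of $n$. We therefore sieve the difference between the polynomial values and a major arc model, for which we do have an exponential saving. The model is then evaluated directly on the box, by an $L^2$ argument that needs no $L^1$ bound.

The counting argument for cubes shows that Theorem \ref{main1} fails for $c>1/\ell$, and we show in Section \ref{special} that the base in Corollary \ref{cor}(ii) must satisfy $g\log g\geq\ell$. Polynomial dependence on the degree is thus correct in both problems, although we expect that $\ell^3$ can be replaced by $\ell^{1+o(1)}$.

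\section{Preliminaries}
Fix a regular class $b\md G$, and write $e(t)=\exp(2\pi it)$.

\subsection{Fourier Analysis on Boxes} For a finitely supported function $f$ on $\Z$ and a finite set $F\subseteq\Z$, let
$$\widehat f(\alpha)=\sum_xf(x)e(x\alpha),\qquad \widehat F=\widehat{1_F},\qquad f(F)=\sum_{x\in F}f(x).$$
Parseval's identity gives
\begin{equation}\label{pars} |f(F)|\leq\norm{\widehat f}_\infty\int_0^1|\widehat F(\alpha)|\,d\alpha,\end{equation}
and the transform of a box factors as
\begin{equation}\label{prod} \frac{\widehat B(\alpha)}{|B|}=\prod_{j=0}^{n-1}\frac1{|D_j|}\sum_{d\in D_j}e(dg^j\alpha).\end{equation}
By convexity,
\begin{equation}\label{convex} 1-y\geq(3/4)^{4y}\quad\text{for }0\leq y\leq1/4,\end{equation}
and it follows that every box satisfies $|B|\geq Ng^{-w(B)}$. Our first estimate is an explicit form of a bound used in \cite{Bour} and \cite{Sw1}.

\begin{lemma}\label{wiener} If $0<c\leq1$ and $F$ is a cylinder with at most $cn$ prescribed positions, then
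$$\int_0^1|\widehat F(\alpha)|\,d\alpha\ll N^{\Phi_g(c)-c}.$$
\end{lemma}

\begin{proof} Let $K_L(\alpha)=\sum_{0\leq y<L}e(y\alpha)$, so that $|K_L(\alpha)|\leq\min\{L,(2\norm\alpha)^{-1}\}$, where $\norm\cdot$ is the distance to the nearest integer. Using the first bound for the nearest point on each side of $0$ and the second for the rest, we have
\begin{equation}\label{leb} \frac1L\sum_{u=0}^{L-1}|K_L(\alpha+u/L)|\leq2+\sum_{1\leq k\leq L/2}\frac1k\leq2+\log(L+1)\leq2+\log(gL).\end{equation}
The $r$ prescribed positions separate runs of $n_0,\dots,n_r\geq0$ free positions, and $\sum(n_i+1)=n+1$. If $r\geq1$ and $L=g^{n_0}$, then $|\widehat F(\alpha)|=|K_L(\alpha)||\widehat{F'}(gL\alpha)|$, where $F'$ is the cylinder formed by the positions above $n_0$. The second factor has period $1/L$, so by (\ref{leb})
$$\int_0^1|\widehat F|\leq\big(2+(n_0+1)\log g\big)\int_0^1|\widehat{F'}|.$$
We iterate, integrate (\ref{leb}) for the last run, and apply the AM-GM inequality to obtain
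$$\int_0^1|\widehat F|\leq\prod_{i=0}^r\big(2+(n_i+1)\log g\big)\leq\Big(2+\frac{(n+1)\log g}{r+1}\Big)^{r+1}.$$
The right side increases with $r$, so it is at most $(2+c^{-1}\log g)^{cn+1}$.
\end{proof}

\noindent Next we average over fractions. The use of the large sieve on blocks of digits goes back to \cite{DM} and \cite{Kon}, and the selection of a lightly restricted block follows \cite{Bour}. A star restricts a sum to reduced residues.

\begin{lemma}\label{ls} If $F$ is a box with $|F|\geq N^{1-\gamma}$, then for all $1\leq R\leq N^{1/4}$ and $z\in\R$,
$$\sum_{\substack{q\leq R\\(q,g)=1}}\ \sideset{}{^*}\sum_{a\bmod q}|\widehat F(a/q+z)|\ll R^{4\gamma}|F|.$$
\end{lemma}

\begin{proof} Let $k=\lfloor2\log_gR\rfloor$. The claim is trivial if $k=0$. Otherwise $2\leq2k\leq n$, so there are at least $n/(4k)$ disjoint runs of $2k$ positions. The product of $|D_j|/g$ over one of them is at least $g^{-4\gamma k}\geq R^{-8\gamma}$. Let the two halves of this run begin at $j_1$ and $j_2$, and let $F_1,F_2\subseteq[0,g^k)$ be the boxes with the corresponding digit sets. Then $|F_1||F_2|\geq g^{2k}R^{-8\gamma}$, and by (\ref{prod})
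$$\frac{|\widehat F(\alpha)|}{|F|}\leq\frac{|\widehat{F_1}(g^{j_1}\alpha)|\,|\widehat{F_2}(g^{j_2}\alpha)|}{|F_1||F_2|}.$$
Multiplication by $g^{j_i}$ permutes the reduced residues modulo $q$, so the large sieve inequality gives
$$\sum_{\substack{q\leq R\\(q,g)=1}}\ \sideset{}{^*}\sum_{a\bmod q}|\widehat{F_i}(g^{j_i}a/q+g^{j_i}z)|^2\ll(g^k+R^2)|F_i|\ll g^k|F_i|.$$
By Cauchy-Schwarz, the sum in the lemma is $\ll g^k(|F_1||F_2|)^{-1/2}|F|\leq R^{4\gamma}|F|$.
\end{proof}

\subsection{Major Arc Models} Fix a smooth $W:\R\to[0,1]$ that is supported on $[1/(2g),2]$ and equals $1$ on $[1/g,1]$. Let $\omega(x)=W(x/N)\rho(x)$. Integration by parts shows that for every fixed $j$,
\begin{equation}\label{decay} I(z):=\int_\R\omega(x)e(zx)\,dx\ll X(1+N|z|)^{-j}.\end{equation}

\begin{definition} A \textit{model} of density $\lambda$ and level $Q$, where $0<\lambda\leq1$ is fixed and $1\leq Q\leq N^{1/4}$, is a function on $\Z$ of the form
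$$\nu(x)=\lambda H\,\omega(x)\,1_{x\equiv h(b)\md H}\sum_{\substack{q\leq Q\\(q,g)=1}}\ \sideset{}{^*}\sum_{a\bmod q}S(a/q)e(-ax/q),$$
where the coefficients are indexed by fractions modulo $1$ and satisfy $S(0)=1$ and $S(a/q)\ll q^{-1/\ell+\epsilon}$.
\end{definition}

\begin{lemma}\label{modelbox} Suppose $\nu$ is a model, $0<\gamma<1/(4\ell)$, and $F\subseteq h(b)+H\Z$ is a box.
\begin{enumerate}[(i)]
\item If $|F|\geq N^{1-\gamma}$, then $\nu(F)\ll X|F|/N$.
\item If $w(F)\leq\gamma n$ and $F\subseteq[N/g,N)$, then $\nu(F)=(1+O(n^{-\eta}))\lambda H\sum_{x\in F}\rho(x)$, where $\eta=\eta(\gamma,\ell)>0$.
\end{enumerate}
\end{lemma}

\begin{proof} In both cases $|F|\geq N^{1-\gamma}$. Writing $\omega(x)=\int I(z)e(-zx)\,dz$ in the terms with $q>1$, we have
$$\nu(F)-\lambda H\omega(F)\ll\int_\R|I(z)|\sum_{\substack{1<q\leq Q\\(q,g)=1}}q^{-1/\ell+\epsilon}\sideset{}{^*}\sum_{a\bmod q}|\widehat F(a/q+z)|\,dz.$$
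By (\ref{decay}) and Lemma \ref{ls}, a range $R/2<q\leq R$ with $R\leq Q$ contributes $O(R^{4\gamma-1/\ell+\epsilon}X|F|/N)$. The exponent of $R$ is negative and $\omega\ll X/N$, so (i) follows by summing over dyadic ranges. We also see that the terms with $q>n^{1/3}$ contribute $O(n^{-\eta}X|F|/N)$.

In case (ii) we have $\omega(F)=\sum_{x\in F}\rho(x)\gg X|F|/N$, so it remains to treat $1<q\leq n^{1/3}$. By (\ref{decay}), we may discard $|z|>N^{-3/4}$. For the other $z$, and for $j<n/2$, we have $\norm{g^j(a/q+z)}\geq1/(2q)$ because $(ag,q)=1$. Since $w(F)\leq n/4$, at least $n/4$ of these positions have $|D_j|>3g/4$. Such a set $D_j$ contains two consecutive digits, and so
$$\Big|\sum_{d\in D_j}e(d\theta)\Big|\leq|D_j|-2+2|\cos\pi\theta|\leq|D_j|\big(1-8\norm\theta^2/g\big).$$
Now (\ref{prod}) gives $|\widehat F(a/q+z)|\leq|F|\exp(-n^{1/3}/(2g))$. There are at most $n^{2/3}$ fractions in question, so their contribution is acceptable.
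\end{proof}

Each $\theta\in\Q/\Z$ is uniquely a sum $\theta_0+\theta_1$, where the denominator of $\theta_0$ divides a power of $g$ and that of $\theta_1$ is coprime to $g$. Given the coefficients $S$ of a model, we define
$$T(\theta)=\begin{cases}e(h(b)\theta_0)S(\theta_1)&\text{if }H\theta_0=0\text{ in }\Q/\Z\\0&\text{otherwise.}\end{cases}$$
We call $\alpha=a/q+z$ a $P$-\textit{approximation} if $(a,q)=1$, $1\leq q\leq P$ and $q|z|\leq P/N$. The next lemma converts the usual major and minor arc estimates into a uniform comparison with a model.

\begin{lemma}\label{crit} Suppose $0<\kappa\leq1/(4\ell)$, $\nu$ is a model of density $\lambda$ and level $Q=N^{\ell\kappa}$, and $P=N^\xi$ with $\xi>\ell\kappa$ fixed. Suppose $\mu$ is a finitely supported function such that
$$\widehat\mu(\alpha)=\lambda T(a/q)I(z)+O(\mathcal E)$$
for every $P$-approximation $\alpha=a/q+z$, and $\widehat\mu(\alpha)\ll\mathcal E$ if $\alpha$ has no $P$-approximation. Then
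$$\norm{\widehat\mu-\widehat\nu}_\infty\ll\mathcal E+XN^{-\kappa+\epsilon}.$$
\end{lemma}

\begin{proof} Take $\epsilon<1/4$ so small that $HQN^\epsilon\leq P$. Let $\Theta\subseteq\Q$ consist of the numbers $k/H+a/q$ with $k,a\in\Z$, $q\leq Q$ and $(q,g)=1$. Expanding the congruence in the definition of $\nu$ into additive characters and applying Poisson summation, we find
$$\widehat\nu(\alpha)=\lambda\sum_{\theta\in\Theta}T(\theta)I(\alpha-\theta).$$
The points of $\Theta$ are separated by at least $(HQ^2)^{-1}\gg N^{-1/2}$. Hence at most one lies within $N^{\epsilon-1}$ of $\alpha$, and by (\ref{decay}) the others contribute $O(1)$. If there is such a point, it gives a $P$-approximation, and the main terms of $\widehat\mu(\alpha)$ and $\widehat\nu(\alpha)$ agree.

If there is none, then $\widehat\nu(\alpha)\ll1$, and we need only bound $T(a/q)I(z)$ for a $P$-approximation $\alpha=a/q+z$. When $a/q\in\Theta$, we have $|z|>N^{\epsilon-1}$ and $I(z)\ll1$. When $a/q\notin\Theta$, either $T(a/q)=0$ or the part of $q$ coprime to $g$ exceeds $Q$. In both cases $T(a/q)\ll Q^{-1/\ell+\epsilon}\leq N^{-\kappa+\epsilon}$.
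\end{proof}

\subsection{Exponential Sum Estimates} Let $\sigma=1/\min\{2^{\ell-1},\ell(\ell-1)\}$. Suppose $f(x)=\beta x^\ell+\cdots\in\R[x]$ and $|\beta-a/q|\leq q^{-2}$ with $(a,q)=1$. Then the sum of $e(f(m))$ over any interval of length at most $M$ is
$$\ll M^{1+\epsilon}\big(q^{-1}+M^{-1}+qM^{-\ell}\big)^\sigma,$$
uniformly in the coefficients. With exponent $2^{1-\ell}$ this is Weyl's inequality (Lemma 2.4 in \cite{vaughan}). With exponent $1/(\ell(\ell-1))$ it is a consequence of the main theorem of \cite{BDG} (see Theorem 5 in \cite{BourV}). Choosing $q\leq M^\ell/U$ by Dirichlet's theorem, we obtain the form that we use.

\begin{lemma}\label{weyl} Suppose $f(x)=\beta x^\ell+\cdots\in\R[x]$, $\mathcal I$ is an interval of length at most $M$, and $1\leq U\leq M$. If there is no $1\leq q\leq U$ with $\norm{q\beta}\leq UM^{-\ell}$, then
$$\sum_{m\in\mathcal I}e(f(m))\ll M^{1+\epsilon}U^{-\sigma}.$$
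\end{lemma}

\noindent Regularity enters through the following evaluation of complete sums.

\begin{lemma}\label{complete} For reduced $a/q$ with $(q,g)=1$, let $S(a/q)$ be the average of $e(ah(m)/q)$ over $m\bmod q$. Then $S(a/q)\ll q^{-1/\ell+\epsilon}$. Moreover, for every reduced fraction $a/q$, the number $T(a/q)$ is the average of $e(ah(m)/q)$ over those $m\bmod qG$ with $m\equiv b\md G$. If $(b,g)=1$, the same holds with both averages restricted to $(m,q)=1$.
\end{lemma}

\begin{proof} The greatest common divisor of $q$ and the nonconstant coefficients of $ah(x)+kx$ divides $a_\ell$. Hua's estimate (Theorem 7.1 in \cite{vaughan}) therefore gives
$$\sum_{m\bmod q}e\big((ah(m)+km)/q\big)\ll q^{1-1/\ell+\epsilon}$$
uniformly in $k\in\Z$. This bounds the first version of $S$. It bounds the second as well, since by M\"obius inversion $1_{(m,q)=1}$ is a combination of additive characters modulo $q$ whose coefficients have absolute sum $O(q^\epsilon)$.

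With $d=\gcd(h'(b),G)$, Taylor's formula gives
$$h(b+Gy)=h(b)+Hh_1(y),\qquad h_1(y)=\frac{h'(b)}d\,y+\frac Gd\,y^2h_2(y),$$
for some $h_2\in\Z[y]$. By regularity, each prime $p\mid g$ divides $G/d$ but not $h'(b)/d$. Hence $(h_1(y)-h_1(y'))/(y-y')$ is coprime to $g$ for $y\neq y'$, so $h_1$ permutes the residues modulo any power of $g$. The average of $e(\theta_0h(b+Gy))$ over $y$ is therefore $e(\theta_0h(b))$ if $H\theta_0=0$, and zero otherwise. The formula for $T$ follows from the Chinese remainder theorem. In the restricted version, $m\equiv b\md G$ already implies $(m,g)=1$.
\end{proof}

\noindent We can now compare the values of $h$ with a model.

\begin{lemma}\label{intmodel} Let $\mu(x)=W(x/N)\cdot\#\{m\in\N : m\equiv b\md G,\ h(m)=x\}$. There is a model $\nu$ of density $1/G$ with
$$\norm{\widehat\mu-\widehat\nu}_\infty\ll XN^{-\kappa_\ell+\epsilon}.$$
\end{lemma}

\begin{proof} We apply Lemma \ref{crit} with the unrestricted averages of Lemma \ref{complete}, $\kappa=\kappa_\ell$ and $P=X^{1-\epsilon}$. This choice of $P$ is allowed because $N^{\ell\kappa_\ell}\leq X^{3/4}$.

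Suppose first that $\alpha$ has no $P$-approximation. Detect the congruence with additive characters and remove $W$ by partial summation. This leaves sums of length $O(X)$ whose phases have leading coefficient $a_\ell\alpha$. Lemma \ref{weyl} with $U=P/a_\ell$ gives $\widehat\mu(\alpha)\ll X^{1-\sigma+2\epsilon}$, which suffices since $\sigma/\ell\geq\kappa_\ell$.

Now let $\alpha=a/q+z$ be a $P$-approximation, and put
\begin{equation}\label{fz} f_z(t)=1_{t>0}\,W(h(t)/N)\,e(zh(t)).\end{equation}
This function is smooth and supported on $t\asymp X$, and its $j$th derivative is $O(((1+N|z|)/X)^j)$. Substituting $x=h(t)$, so that $dt=(1+O(1/X))\rho(x)\,dx$, we have
\begin{equation}\label{intf} \int f_z(t)\,dt=I(z)+O(1).\end{equation}
Split the inputs into $q$ classes modulo $qG$ and apply Poisson summation in each. Since $q(1+N|z|)/X\leq2X^{-\epsilon}$, integration by parts gives
$$\int f_z(t)e\big(-kt/(qG)\big)\,dt\ll X(X^\epsilon|k|)^{-j}\qquad(k\neq0)$$
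for every fixed $j$. The nonzero frequencies thus contribute $O(1)$, and by Lemma \ref{complete} and (\ref{intf}) we have $\widehat\mu(\alpha)=G^{-1}T(a/q)I(z)+O(1)$.
\end{proof}

\subsection{Primes in Arithmetic Progressions} For prime inputs we need major arcs of polynomial size, which the following result supplies.

\begin{lemma}[\cite{QRH}]\label{qrh} No Dirichlet $L$-function has a zero with real part greater than $7/8$.
\end{lemma}

\noindent By the explicit formula (Chapter 19 of \cite{Dav}), it follows that for $Y\geq2$ and $(a,q)=1$,
\begin{equation}\label{pnt} \sum_{\substack{m\leq Y\\ m\equiv a\md q}}\Lambda(m)=\frac Y{\phi(q)}+O\big(Y^{7/8}\log^2(qY)\big),\end{equation}
where $\Lambda$ is the von Mangoldt function.

\section{Integer Inputs}

\subsection{The Model Case}\label{modelS} For a cylinder, the preceding estimates combine without any sieve.

\begin{proof}[Proof of Theorem \ref{modelI}] Take $h(x)=x^3$ and $g=G=10$. Exactly one class $b\md{10}$ has cubes with the prescribed last digit. Since $3b^2$ is coprime to $10$, this class is regular, $H=10$, and $B\subseteq h(b)+H\Z$.

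Let $\mu$ and $\nu$ be as in Lemma \ref{intmodel}. Because $B\subseteq[N/10,N)$, the number of cubes in $B$ is $\mu(B)$. With $c=1/36$ we have $\Phi_{10}(c)<0.082<1/12=\kappa_3$ and $|B|\geq N^{1-c}$. Hence (\ref{pars}) and Lemma \ref{wiener} give
$$\mu(B)-\nu(B)\ll XN^{-1/12+\epsilon}N^{0.082-c}\ll N^{-1/1000}\,X|B|/N.$$
Lemma \ref{modelbox}(ii), with $\gamma=c$ and $\lambda H=1$, evaluates $\nu(B)$. Its main term is $\gg X|B|/N$, which completes the proof.
\end{proof}

\subsection{The General Case} Apart from Lemma \ref{intmodel}, the only property of the polynomial values that we need is that their counting function is nonnegative. We isolate this so that it can be reused for primes.

\begin{definition} A finitely supported function $\mu:\Z\to[0,\infty)$, depending on $n$, is $\kappa$-\textit{uniform of density} $\lambda$ if it vanishes outside $h(b)+H\Z$ and there is a model $\nu$ of density $\lambda$ with $\norm{\widehat\mu-\widehat\nu}_\infty\ll XN^{-\kappa+\epsilon}$ for every $\epsilon>0$.
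\end{definition}

\begin{theorem}\label{M1} Suppose $\mu$ is $\kappa$-uniform of density $\lambda$, and $c>0$ satisfies $\Phi_g(c)<\kappa\leq1/(4\ell)$. There exists $\eta>0$ such that for every box $B$ with $0\notin D_{n-1}$ and $w(B)\leq cn$,
$$\mu(B)=\big(1+O(n^{-\eta})\big)\lambda H\sum_{\substack{x\in B\\x\equiv h(b)\md H}}\rho(x).$$
\end{theorem}

\begin{proof}[Proof that Theorem \ref{M1} implies Theorem \ref{main1}] The function $\mu$ of Lemma \ref{intmodel} is $\kappa_\ell$-uniform of density $1/G$. Since $W(x/N)=1$ on $B$, the count in Theorem \ref{main1} is $\mu(B)$.
\end{proof}

\noindent Fix $t$ with $H\mid g^t$. Theorem \ref{M1} rests on the following sieve estimate for boxes in which each position is either prescribed or only lightly restricted. We write $\mathrm e=\exp(1)$.

\begin{lemma}\label{sieve} Suppose $\mu$ is $\kappa$-uniform with model $\nu$, and $c>0$ satisfies $\Phi_g(c)<\kappa\leq1/(4\ell)$. Let $B\subseteq h(b)+H\Z$ be a box, and let $A\supseteq\{0,\dots,t-1\}$ be a set of $u$ prescribed positions such that $s_j<g/4$ for all $j\notin A$. If $r$ is a positive integer with
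$$\frac4g\sum_{j\notin A}s_j\leq r\leq cn-u,$$
then $\mu(B)-\nu(B)\ll(\mathrm e/3)^r\,X|B|/N$.
\end{lemma}

\subsubsection{Proof of Theorem \ref{M1}} Choose $c_1>c$ with $\Phi_g(c_1)<\kappa$. Let $A$ consist of the positions $0,\dots,t-1$ and all positions with $s_j\geq g/4$, and let $u=|A|$. Partition $B$ according to the digits in $A$. It is enough to prove the formula for each part $B'$, which is a box with
$$w(B')=u+\frac4g\sum_{j\notin A}s_j\leq cn+t.$$
Each part lies in one class modulo $H$. If this is not the class of $h(b)$, both sides of the formula vanish. Otherwise, put $r=\lfloor c_1n\rfloor-u$. For large $n$ we have
$$r\geq\frac4g\sum_{j\notin A}s_j+\frac{(c_1-c)n}2,$$
so Lemma \ref{sieve} applies with $c_1$ in place of $c$. It shows that $\mu(B')-\nu(B')$ is exponentially small in $n$ relative to $X|B'|/N$. Finally, $w(B')\leq c_1n$ and $c_1<1/(4\ell)$, so Lemma \ref{modelbox}(ii) gives the required formula for $\nu(B')$, with main term $\gg X|B'|/N$. \qed

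\subsubsection{Proof of Lemma \ref{sieve}} By (\ref{convex}),
\begin{equation}\label{dens} \frac{|B|}N=g^{-u}\prod_{j\notin A}(1-s_j/g)\geq g^{-u}(3/4)^r.\end{equation}
By (\ref{pars}) and Lemma \ref{wiener}, every cylinder $F$ with at most $u+r$ prescribed positions satisfies
\begin{equation}\label{cyl} \mu(F)-\nu(F)\ll XN^{-\kappa+\epsilon}N^{\Phi_g(c)-c}\ll XN^{-c}\leq Xg^{-u-r}.\end{equation}
If $g\leq4$, then $s_j=0$ for all $j\notin A$. In that case $B$ is a cylinder of size $Ng^{-u}$, and (\ref{cyl}) proves the lemma. Assume from now on that $g\geq5$.

Let $C\supseteq B$ be the cylinder that retains only the digits prescribed in $A$, and note that $C\subseteq h(b)+H\Z$. A \textit{pattern} $\pi$ consists of a set $J$ of positions outside $A$ together with an excluded digit $d_j\notin D_j$ for each $j\in J$. We write $|\pi|=|J|$. The number of patterns with $|\pi|\leq r$ is at most
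\begin{equation}\label{count} \sum_{k=0}^r\frac1{k!}\Big(\sum_{j\notin A}s_j\Big)^k\leq\sum_{k=0}^r\frac{(gr/4)^k}{k!}\leq(\mathrm eg/4)^r.\end{equation}
To each pattern we attach the cylinder
$$C_\pi=\{x\in C : x_j=d_j\text{ for all }j\in J\},$$
and, when $|\pi|=r$, the smaller box
$$C_\pi^*=\{x\in C_\pi : x_j\in D_j\text{ for all }j<\min J\}.$$
Brun's pure sieve, with its remainder written exactly, states that
\begin{equation}\label{brun} 1_B=\sum_{|\pi|<r}(-1)^{|\pi|}1_{C_\pi}+(-1)^r\sum_{|\pi|=r}1_{C_\pi^*}.\end{equation}
Indeed, both sides equal $1$ on $B$ and vanish outside $C$. If $x\in C$ has excluded digits in exactly $v\geq1$ positions, then the first sum is $\sum_{k<r}(-1)^k\binom vk=(-1)^{r-1}\binom{v-1}{r-1}$. The second sum counts the $r$-element subsets of these positions that contain the least one, and there are $\binom{v-1}{r-1}$ of those.

We claim that (\ref{cyl}) also holds for $F=C_\pi^*$. As in (\ref{dens}),
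$$\frac{|C_\pi|}N\geq\frac{|C_\pi^*|}N\geq g^{-u-r}(3/4)^r\geq(2g)^{-cn}\geq N^{-\Phi_g(c)}.$$
Hence Lemma \ref{modelbox}(i), with $\gamma=\Phi_g(c)$, shows that $\nu(C_\pi)$ and $\nu(C_\pi^*)$ are both $O(Xg^{-u-r})$. Since $\mu$ is nonnegative, (\ref{cyl}) now gives
$$0\leq\mu(C_\pi^*)\leq\mu(C_\pi)\leq|\nu(C_\pi)|+|\mu(C_\pi)-\nu(C_\pi)|\ll Xg^{-u-r},$$
which proves the claim. Summing $\mu-\nu$ against (\ref{brun}), and then using (\ref{count}) and (\ref{dens}), we conclude that
$$\mu(B)-\nu(B)\ll(\mathrm eg/4)^rXg^{-u-r}=(\mathrm e/4)^rXg^{-u}\leq(\mathrm e/3)^r\,X|B|/N,$$
as required. \qed

\section{Prime Inputs} To apply Theorem \ref{M1} to primes, we need a minor arc estimate whose exponent is polynomial in the degree. Estimates of this kind go back to Vinogradov, and sharper constants are known for monomials (see \cite{KW}). We include a proof of the form that we need.

\begin{lemma}\label{min} Let $\tau=1/(120\ell^2)$, and suppose $f(x)=\beta x^\ell+\cdots\in\R[x]$ and $Y\ll X$. If
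$$\Big|\sum_{m\leq Y}\Lambda(m)e(f(m))\Big|\geq X^{1-\tau},$$
then there is a positive integer $q\ll X^{1/10}$ with $\norm{q\beta}\ll X^{1/10-\ell}$.
\end{lemma}

\begin{proof}[Proof that Lemma \ref{min} implies Theorem \ref{main2}] Let $\kappa=1/(120\ell^3)$, so that $XN^{-\kappa}=X^{1-\tau}$. By Theorem \ref{M1}, it suffices to show that
$$\mu(x)=W(x/N)\sum_{\substack{p\equiv b\md G\\h(p)=x}}\log p$$
is $\kappa$-uniform of density $1/\phi(G)$. We apply Lemma \ref{crit} with $P=X^{1/9}$ and the restricted averages of Lemma \ref{complete}. Including prime powers changes $\widehat\mu$ by $O(X^{1/2+\epsilon})$, so we may use the weight $\Lambda$.

If $\alpha$ has no $P$-approximation, we remove the congruence and the factor $W$ as in Lemma \ref{intmodel}. Lemma \ref{min}, with $\beta=a_\ell\alpha$, then gives $\widehat\mu(\alpha)\ll X^{1-\tau}$.

If $\alpha=a/q+z$ is a $P$-approximation, we split the inputs into the $\phi(qG)/\phi(G)\leq q$ reduced classes modulo $qG$ that lie over $b$. The function $f_z$ of (\ref{fz}) has total variation $O(1+N|z|)$. Partial summation with (\ref{pnt}), followed by (\ref{intf}) and Lemma \ref{complete}, therefore gives
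$$\widehat\mu(\alpha)=\frac{T(a/q)I(z)}{\phi(G)}+O\big(q(1+N|z|)X^{7/8+\epsilon}\big).$$
The error is $O(X^{71/72+\epsilon})=O(X^{1-\tau})$, as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{min}] Put $\Delta=X^{3\tau}$ and $U=\Delta^{\ell^2}=X^{1/40}$. Apply Vaughan's identity (Chapter 24 of \cite{Dav}) with both parameters equal to $X^{1/4}$, split into dyadic ranges, and use partial summation and the divisor bound. In the bilinear term, let $k$ denote the variable with the shorter range. We obtain $1\leq K\ll X^{1/2}$ and $M\asymp X/K$ such that either
$$\sum_{K\leq k<2K}\Big|\sum_{m\in\mathcal I_k}e(f(km))\Big|\gg X^{1-\tau-\epsilon}$$
for some intervals $\mathcal I_k\subseteq[1,M]$, or else $K\gg X^{1/4}$ and
$$\sum_{m\leq M}\Big|\sum_{\substack{K\leq k<2K\\km\leq Y}}c_ke(f(km))\Big|\gg X^{1-\tau-\epsilon}$$
for some $|c_k|\leq1$. In the first case put $k'=0$. In the second, Cauchy-Schwarz gives
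$$\sum_{K\leq k,k'<2K}\Big|\sum_{m\leq\min\{M,Y/k,Y/k'\}}e\big(f(km)-f(k'm)\big)\Big|\gg K^2MX^{-2\tau-2\epsilon}.$$
The diagonal contributes only $O(KM)$, and we fix the $k'$ with the largest remaining contribution.

In either case there is a set $\mathcal K$ of at least $K/\Delta$ integers $k\in[K,2K)$, different from $k'$, for which the sum of $e(f(km)-f(k'm))$ over some subinterval of $[1,M]$ has modulus at least $M/\Delta$. Since $U^\sigma\geq\Delta^{\ell/(\ell-1)}$, Lemma \ref{weyl} provides for each $k\in\mathcal K$ a positive integer $q_k\leq U$ such that
\begin{equation}\label{rk} \norm{r_k\beta}\leq UM^{-\ell},\qquad\text{where}\qquad 1\leq r_k:=q_k|k^\ell-k'^\ell|\leq R:=U(2K)^\ell.\end{equation}
By Dirichlet's theorem, choose coprime $a$ and $q$ with $1\leq q\leq4R$ and $|q\beta-a|\leq1/(4R)$. Then
\begin{equation}\label{near} \norm{r_ka/q}\leq UM^{-\ell}+1/(4q)\qquad(k\in\mathcal K).\end{equation}

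Suppose that $q\geq M^\ell/(2U)$. By (\ref{near}), the $r_k$ lie in $O(qUM^{-\ell})$ classes modulo $q$. As $q\leq4R$ and $K\ll M$, they take $O(RUM^{-\ell})=O(U^2)$ values. Each value arises from $O(X^\epsilon)$ integers $k$ by the divisor bound, so $K\ll\Delta U^2X^\epsilon\ll U^3$. Moreover $M^\ell\leq8UR$, so $M\ll UK$. Together these give $X\ll KM\ll U^7$, a contradiction.

Therefore $q<M^\ell/(2U)$, and (\ref{near}) forces $q\mid r_k$ for all $k\in\mathcal K$. Thus $q/(q,q_k)$ divides $k^\ell-k'^\ell$. By the divisor bound, some $d\mid q$ with $d\geq q/U$ divides $k^\ell-k'^\ell$ for $\gg X^{-\epsilon}K/\Delta$ elements of $\mathcal K$.

If $p^v\mid k^\ell-k'^\ell$, then $v_p(k-\zeta)\geq v/\ell$ for one of the roots $\zeta$ of $x^\ell-k'^\ell$ in $\overline{\Q}_p$. This confines $k$ to at most $\ell$ classes modulo $p^{\lceil v/\ell\rceil}$. Hence the solutions of $d\mid k^\ell-k'^\ell$ lie in $O(d^\epsilon)$ classes to a modulus at least $d^{1/\ell}$, and so
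$$K/\Delta\ll X^\epsilon\big(Kd^{-1/\ell}+1\big).$$
It follows that $d\leq\Delta^{2\ell}$ or $K\leq\Delta^2$. Using $q\leq Ud$ in the first case and $q\leq4R$ in the second, we get $q\ll U\Delta^{2\ell}\leq U^2$.

Finally, some $k\in\mathcal K$ has $|k-k'|\geq K/(2\Delta)$, and hence $r_k\gg(K/\Delta)^\ell$. Since $q\mid r_k$ and $r_k|\beta-a/q|\leq1/4$, we have $r_k|\beta-a/q|=\norm{r_k\beta}$. By (\ref{rk}),
$$|q\beta-a|\ll qU\Delta^\ell(KM)^{-\ell}\ll U^4X^{-\ell},$$
and $U^4=X^{1/10}$.
\end{proof}

\section{Some Remarks on Special Cases and Limitations}\label{special}

We begin with the numerical consequences of Theorem \ref{main1}.

\begin{proof}[Proof of Corollary \ref{cor}] The function $y^{-1}\log(2+y/c)$ decreases for $y>0$, so $\Phi_g(c)\leq\Phi_2(c)$. For $c=1/(10\ell^3\log\ell)$, the inequality $\Phi_2(c)<\ell^{-3}$ reads
$$1+\log_2\big(2+10\ell^3\log\ell\,\log2\big)<10\log\ell.$$
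This holds at $\ell=2$. It persists because, for $\ell\geq2$, the derivative of the left side with respect to $\log\ell$ is less than $7$. This proves (i).

For (ii), let $s=\lfloor g/(9\ell^3)\rfloor\geq1$ and $c=4s/g$, so that $w(B)\leq cn+1$. Since $g\geq72$, we have $2+c^{-1}\log g\leq2+(g\log g)/4\leq g^{6/5}$. Hence $\Phi_g(c)\leq 11c/5<\ell^{-3}$, and Theorem \ref{main1} applies with a slightly larger value of $c$.
\end{proof}

\noindent The same calculation allows $g/(1080\ell^3)$ excluded digits per position in Theorem \ref{main2}. In small degrees, direct evaluation of $\Phi_g$ shows that the following proportions of the digits of $h(m)$ can be prescribed.
$$\begin{array}{c|ccc} &\ell=2&\ell=3&\ell=4\\ \hline g=2&1/50&1/83&1/276\\ g=10&1/22&1/36&1/110\\ g\to\infty&1/8-o(1)&1/12-o(1)&1/32-o(1)\end{array}$$

For $h(x)=x^\ell$ the local conditions are easy to check. If $G=g^j$ with $2^j>\ell$, then every class coprime to $g$ is regular. Summing over these classes, Theorem \ref{main1} counts all $\ell$th powers in $B$ that are coprime to $g$, and Theorem \ref{main2} counts all $\ell$th powers of primes in $B$. Taking $b=1$, we see that infinitely many $\ell$th powers avoid any given set of at most $g/(9\ell^3)$ digits that contains neither $0$ nor $1$. Likewise, $\Phi_{100}(1/25)<0.082<\kappa_3$ and cubing permutes the units modulo $100$, so for each digit in base $100$ there are infinitely many cubes that omit it.

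Finally, no statement like Corollary \ref{cor}(ii) can hold when $g\log g<\ell$, even with one excluded digit per position. Leave the last $t$ positions free and exclude only $0$ from the leading position, so that the main term is positive. From every other position exclude one digit, chosen independently and uniformly at random. The expected number of values of $h$ in the resulting box is
$$\ll X(1-1/g)^n\leq\exp\Big(n\Big(\frac{\log g}\ell-\frac1g\Big)\Big)=o(1),$$
so some such box contains none. The gap between this obstruction and our range comes from the exponent $\sigma\approx\ell^{-2}$ in Lemma \ref{weyl}. Theorem \ref{M1} itself accepts any $\kappa\leq1/(4\ell)$, so $\kappa$-uniformity with $\kappa\gg1/\ell$ would close the gap up to a factor of order $\log\ell$.

\end{document}
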